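\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{stmaryrd}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\one}{^{(1)}}
\newcommand{\two}{^{(2)}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\re}{Re}

\title[Singularities of area-minimizing surfaces]{Singularities of area-minimizing surfaces in $\R^4$ are algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all germs of $2$-dimensional area-minimizing integral currents in $\R^4$. Near an interior point, such a current is congruent to the image of a complex plane curve under a diffeomorphism $x\mapsto x+\overline{K(x)}$ with $K$ holomorphic, and we give a necessary and sufficient condition on $K$. The singularities are therefore exactly those of algebraic curves, up to real-analytic diffeomorphism, although the surfaces need not be holomorphic. We also prove that in a $4$-manifold of positive isotropic curvature, such as $S^4$, area-minimizing surfaces have no interior singularities.
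\end{abstract}
\maketitle

Complex curves in $\C^2$ minimize area \cite{federer}, and they provide the standard examples of singular minimizers. For complete surfaces there are strong converses. Micallef \cite{micallef} proved that complete, oriented, parabolic stable surfaces in $\R^4$ are holomorphic, and Edelen, Franco Reyna and Minter \cite{EFM} showed that entire minimizing $2$-currents in $\R^4$ of quadratic area growth are sums of rotated or reflected algebraic curves. See \cite{EFM2, li-wang, sagman} for higher codimension.

Less is known about the local problem of which singularities a minimizing surface can have. By Almgren \cite{almgren}, Chang \cite{chang} and De Lellis--Spadaro--Spolaor \cite{DSS}, a minimizing $2$-current is locally a finite sum of branched minimal disks. Morgan \cite{morgan} showed that their tangent planes are complex for a common complex structure. Micallef--White \cite{MW} showed that, to leading order, two sheets of a minimizing disk separate holomorphically for some complex structure. In dimension four they deduced that the knot of a minimizing branch point is an iterated torus knot, which fails for general minimal disks \cite{MW, soret-ville}. Krummel--Wickramasekera \cite{KW3, KW4} have recently obtained leading order expansions in all dimensions. These conditions are all necessary ones. As far as we know, it has been open whether one complex structure must serve for all pairs of sheets. In the other direction, White \cite[Section 4]{white:lectures} asked whether a connected least-area surface with a true branch point has to be holomorphic.

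Here we give a condition which is both necessary and sufficient for a singular surface in $\R^4$ to be locally minimizing, and it settles both questions. We then show that Euclidean space is a borderline case: under positive isotropic curvature there are no singularities at all.

\vspace{3mm}

We identify $\R^4\equiv\C^2$, with coordinates $(z,w)$, and write $\ord$ for the order in $z$ of a Puiseux series. A branched minimal disk through $0$ has the form $h+\bar k$, where $h=(z,w)$ and $k=(k\one,k\two)$ are holomorphic and $dz\,dk\one+dw\,dk\two=0$. Expressing $w$ and $k$ as Puiseux series in $z$ gives its \emph{sheets} $(z,w_i(z),k_i(z))$.

The classification is the following.

\begin{theorem}\label{thm:main}
Let $T$ be an integral $2$-current in a neighborhood of $0\in\R^4$, with $\del T=0$ and $0\in\spt T$. The following are equivalent.
\begin{enumerate}
\item[\textnormal{(i)}] $T$ is area-minimizing in some ball about $0$.
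\item[\textnormal{(ii)}] After an orthogonal transformation, near $0$ we have
\[
T=\Phi_\#\sum_\alpha m_\alpha\llbracket C_\alpha\rrbracket,\qquad \Phi(x)=x+\overline{K(x)}.
\]
Here the $m_\alpha$ are positive integers, the $C_\alpha$ are the branches of a complex curve $C\subset\C^2$ with reduced equation $f=0$, and $K:(\C^2,0)\to(\C^2,0)$ is a holomorphic germ satisfying $dz\,dK\one+dw\,dK\two=0$ on $TC$ and
\begin{equation}\label{eqn:K}
|DK(x)|=o(|Df(x)|)\quad\text{as $x\to0$ along $C$}.
\end{equation}
\item[\textnormal{(iii)}] After an orthogonal transformation, $T$ is near $0$ a sum of branched minimal disks with positive multiplicities, whose sheets satisfy $w_i=O(z)$, $k_i=o(z)$ and
\begin{equation}\label{eqn:crit}
\ord(k_i-k_j)>\sum_l\min\{\ord(w_i-w_j),\ord(w_i-w_l)\}\quad\text{for all }i\ne j.
\end{equation}
Here $i,j,l$ run over the sheets of all the disks, and multiplicities are ignored.
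\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:examples}
Condition \eqref{eqn:crit} involves finitely many Taylor coefficients. For a minimizer it holds in any orthonormal coordinates in which $w_i=O(z)$, $k_i=o(z)$ and $\min\ord(k_i-k_j)>\min\ord(w_i-w_j)$. For example, of the two branched minimal disks
\[
\big(\zeta^2-\tfrac37\bar\zeta^7,\ \zeta^3+\tfrac13\bar\zeta^6\big),\qquad
\big(\zeta^2-\tfrac12\bar\zeta^6,\ \zeta^3+\tfrac25\bar\zeta^5\big),
\]
the first minimizes area near $0$, and the second does so in no neighborhood of $0$. The first is not holomorphic for any orthogonal complex structure, so White's question has a negative answer. On the other hand, no disk with $h=(\zeta^4,\zeta^6)$ and $k\two=\zeta^n$, with $n\geq7$ odd, is minimizing near $0$, however large $n$ is.
\end{remark}

\begin{remark}
The theorem has content even for two smooth disks meeting orthogonally. The surface $\{w=\bar z^n\}\cup\{z=0\}$ is minimizing near $0$ when $n\geq3$, but not when $n=2$. So curves which are holomorphic for different complex structures can cross in a locally minimizing way. The question raised in \cite{EFM}, whether they can coexist in an entire minimizer, is thus a global one.
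\end{remark}

\begin{cor}\label{cor:main}
Let $T$ be an area-minimizing integral $2$-current in an open subset of $\R^4$, and let $x\in\spt T\setminus\spt\del T$. Then a real-analytic diffeomorphism from a neighborhood of $x$ to a neighborhood of $0\in\C^2$ carries $\spt T$ to a complex algebraic curve. In particular the link of $T$ at $x$ is an algebraic link or the mirror image of one. Every singular plane curve germ arises in this way from a $T$ which is not holomorphic for any orthogonal complex structure.
\end{cor}

Our second theorem concerns curved spaces. Recall from \cite{micallef-moore} that a Riemannian manifold has \emph{positive isotropic curvature} at $x$ if
\[
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0
\]
for every orthonormal $4$-frame at $x$.

\begin{theorem}\label{thm:pic}
Let $T$ be an area-minimizing integral $2$-current in a smooth Riemannian $4$-manifold $M$, and let $x\in\spt T\setminus\spt\del T$. If $M$ has positive isotropic curvature at $x$, then $\spt T$ is a smooth embedded surface near $x$.
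\end{theorem}

\begin{remark}
Thus every solution of the oriented Plateau problem for curves in the round $S^4$, or in $S^3\times\R$, is free of interior branch points and self-intersections. Strict positivity is needed, as complex curves in $\C^2$ or $\mathbb{CP}^2$ show. Smoothness was previously known for minimizing cycles in generic metrics \cite{moore, white:generic}.
\end{remark}

The proofs compare $T$ with the smoothings $\{f=t\}$ of a nearby complex curve. Restoring the boundary costs only $O(|t|^2)$, while the necks of $\{f=t\}$ are much wider than $|t|$. We show that a failure of \eqref{eqn:crit}, or positive isotropic curvature, allows more than this to be saved. The saving comes from the positivity of a period pairing on a limiting algebraic curve (Lemma \ref{lem:neck}). For the converse we write down a calibration.

\section{Proof of Main Results}

We write $a\cdot b$ for the complex bilinear product on $\C^2$. Points of $\C^4$ are written $Z=(h,k)=(z,w,k\one,k\two)$, and we put $\Pi Z=h+\bar k\in\R^4$ and $\mathbf e_w=(0,1,0,0)$. The last three components of $A\in\C^4$ are denoted $A^w,A\one,A\two$. On a Riemann surface, $\del$ and $\dbar$ are the derivatives in a local coordinate, and integrals are taken with respect to Lebesgue measure in that coordinate. A prime means $d/dz$.

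We use the following known description of minimizers.

\begin{theorem}[Local structure, \cite{chang, DSS, morgan}]\label{thm:chang}
Let $T$ be an area-minimizing integral $2$-current in a smooth Riemannian $4$-manifold, and let $x\in\spt T\setminus\spt\del T$. Near $x$ we have $T=\sum m_\alpha (X_\alpha)_\#\llbracket D\rrbracket$, with $m_\alpha\geq1$, for finitely many smooth, injective, conformal harmonic maps $X_\alpha$ of the disk, whose images meet only at $X_\alpha(0)=x$. In normal coordinates at $x$, each image is a $Q_\alpha$-valued Lipschitz graph over an oriented plane $P_\alpha$, and its sheets over $y\in P_\alpha$ are separated by at least a fixed power of $|y|$. The $P_\alpha$ are complex lines for one orthogonal complex structure.
\end{theorem}

Since masses add, the sum of any of these disks, each with multiplicity one, is also minimizing. Until the proof of Theorem \ref{thm:main}, we let $T$ be such a sum in $\R^4$, with $x=0$. We choose coordinates in which the $P_\alpha$ are complex lines different from $\{z=0\}$, and parameters for which $z=\zeta^{Q_\alpha}$. This gives $Q=\sum Q_\alpha$ distinct sheets $Z_i=(z,w_i,k_i)$ over a small disk $|z|\leq r_0$, with $w_i=O(z)$ and $k_i=o(z)$. Put $g_i=(k_i\two)'$. Conformality says $(k_i\one)'+g_iw_i'=0$, and hence
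\begin{equation}\label{eqn:null}
(k_i\one-k_j\one)'+w_j'(g_i-g_j)+g_i(w_i'-w_j')=0.
\end{equation}

For a smooth map $Z=(h,k)$ from a Riemann surface to $\C^4$, define the \emph{defect}
\[
\cD(Z)=\int|\dbar Z|^2+2\re(\dbar h\cdot\del k).
\]
The Dirichlet energy $E$ of $X=\Pi Z$ has density $\mathfrak e=|\del X|^2+|\dbar X|^2$. Expanding it gives a variant of Wirtinger's identity:
\begin{equation}\label{eqn:energy}
\mathfrak e=Z^*\Theta+2|\dbar Z|^2+4\re(\dbar h\cdot\del k),
\end{equation}
where $\Theta=\frac i2\sum dZ\wedge d\bar Z+\re(i\sum dh\wedge dk)$ is a constant $2$-form on $\C^4$.

A \emph{competitor} is a smooth map $\tilde Z$ from a compact bordered Riemann surface, possibly disconnected, to a small ball in $\C^4$, with the same boundary current as the sheets $Z_i$ over $|z|\leq r_0$. Energy is at least area, with equality for conformal maps. So \eqref{eqn:energy}, Stokes' theorem and minimality give
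\begin{equation}\label{eqn:D}
\cD(\tilde Z)\geq0\quad\text{for every competitor }\tilde Z.
\end{equation}

\vspace{3mm}

We arrange the sheets in a tree, as is usual for plane curves (cf.~\cite{kuo-lu}). For a set $I$ of sheets let
\[
p_I=\min_{i,j\in I}\ord(Z_i-Z_j),\qquad e_I=\min_{i,j\in I}\ord(k_i-k_j)\geq p_I.
\]
The set of all sheets is a \emph{cluster}, called the \emph{root}. If $I$ is a cluster with $\#I\geq2$, its \emph{children} are the classes of the equivalence relation $\ord(Z_i-Z_j)>p_I$ on $I$, and these are again clusters. We call such an $I$ \emph{positive} if $e_I>p_I$, and \emph{negative} otherwise. Only the root can have $p_I=1$, and it is then positive.

The \emph{center} $Z_I=(z,w_I,k_I)$ is the mean of the sheets in $I$, except that we set $Z_I=(z,0,0)$ when $p_I=1$. It is holomorphic in $\eta=z^{1/N}$, where $N$ is the number of conjugates of $I$ under monodromy. Constructions on $I$ are made over the $\eta$-disk, and so take care of all its conjugates at once.

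Suppose $1<p_I<\infty$, and put $s=Np_I$. For $i\in I$ we have
\[
Z_i=Z_I+A_i\eta^s+o(\eta^s),\qquad A_i\in\{0\}\times\C^3,\qquad \textstyle\sum A_i=0,
\]
and \eqref{eqn:null} gives $A_i\one=-w_I'(0)A_i\two$. So $I$ is positive exactly when all $A_i\two$ vanish.

A \emph{model} is a smooth map $Y$ to $\{0\}\times\C^3$, defined on a branched covering of the $\eta$-plane of degree $\#I$, whose sheets outside some disk $|\eta|<\Lambda$ are the $A_i\eta^s$. To \emph{graft} $Y$ at scale $\varrho$, we replace the sheets of $I$ over $|\eta|\leq\Lambda\varrho$ by $Z_I(\eta)+\varrho^sY(\eta/\varrho)$, and cut off the terms $o(\eta^s)$ on $\Lambda\varrho\leq|\eta|\leq2\Lambda\varrho$. The result is a competitor with defect
\begin{equation}\label{eqn:graft}
\varrho^{2s}(\cD(Y)+o(1))\quad\text{as }\varrho\to0.
\end{equation}
Indeed, the only term involving $Z_I$ pairs the holomorphic function $\del k_I\two$ with $\dbar$ of the sum of $w-w_I$ over the new sheets. That sum has compact support, so the term vanishes.

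The next lemma is essentially due to Micallef--White \cite{MW}. We include a proof in the form we need.

\begin{lemma}\label{lem:sign}
If $I$ is negative, then $A_i^w=0$ for all $i\in I$.
\end{lemma}

\begin{proof}
Let $Y$ be holomorphic on a branched covering of the $\eta$-plane, with sheets $Y_i=A_i\eta^s+O(1)$ at infinity. Cut off the bounded terms far away, using a radial function of small Dirichlet integral. The resulting model has defect arbitrarily close to $-2\pi\re\res(Y)$, where
\[
\res(Y)=\frac1{2\pi i}\oint\sum_{j\in I}(Y_j^w-A_j^w\eta^s)\,d(A_j\two\eta^s)
\]
is taken over a large circle. Replacing $Y$ by $c^sY(\eta/c)$, with $c\in\C^*$, multiplies $\res(Y)$ by $c^{2s}$. So \eqref{eqn:D} and \eqref{eqn:graft} force $\res(Y)=0$.

If $s$ is an integer, replace two of the sheets $A_i\eta^s$, $A_j\eta^s$ by
\[
\tfrac12(A_i+A_j)\eta^s\pm\tfrac12(A_i-A_j)\sqrt{\eta^{2s}+1}.
\]
This gives $(A_i^w-A_j^w)(A_i\two-A_j\two)=0$ for all $i,j$. The $A_i\two$ are not all equal, so the $A_i^w$ are all equal, and hence zero.

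Otherwise $s=m/q$ in lowest terms with $q\geq2$, and the sheets fall into groups consisting of the $q$ branches of one function $A\eta^s$. Replace a group by $Ay$, where $y^q-y^{q-2}=\eta^m$. Since $y=\eta^s+\eta^{-s}/q+\cdots$, we get $A^wA\two=0$. It remains to exclude two groups $A\eta^s$, $B\eta^s$ with $A^wB\two\neq0$ and $A\two=B^w=0$. Replace these by $Ay(x)+By(1/x)$ on the covering $\eta=x^q+x^{-q}$, where $y(x)=\sum_{l<s/2}\binom sl x^{m-2ql}$ is the polynomial part of $\eta^s$ at $x=\infty$. Then
\[
\res(Y)=A^wB\two\sum_{l<s/2}(m-2ql)\binom sl^2\neq0.\qedhere
\]
\end{proof}

Next we show that a negative cluster can save area if one of its sheets is allowed a pole in the $w$-direction.

\begin{lemma}\label{lem:pole}
Let $I$ be negative, let $a\geq1$ be an integer, and let $b\in\C^*$. There are a model $Y$ with $Y^w=0$, a disk about $\eta=0$ in one unramified sheet of its domain, and a radial cutoff function $\chi_1$ supported in that disk, such that $Y=0$ and $\chi_1=1$ near the center of the disk, and
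\[
\cD(Y+\chi_1b\eta^{-a}\mathbf e_w)<0.
\]
Here the center is omitted from the integral.
\end{lemma}

\begin{proof}
If $s$ is not an integer, write $s=m/q$ in lowest terms, choose a group $A\eta^s$ with $A\two\neq0$, and put $B=0$. If $s$ is an integer, put $q=2$ and $m=2s$, and choose two sheets $(B\pm A)\eta^s$ with $A\two\neq0$. Replace these $q$ sheets by $B\eta^s+Ay$, where
\[
y^q=\eta^m+c\eta+1.
\]
As $m-s\geq1$, we obtain a holomorphic $Y$ with $Y_i=A_i\eta^s+O(1)$, and $Y^w=0$ by Lemma \ref{lem:sign}.

On the sheet where $y(0)=1$, the coefficient $Y_a$ of $\eta^a$ in $Y\two$ is a polynomial in $c$ with leading term $A\two\binom{1/q}ac^a$. Choose $c$ with $\re(bY_a)>0$, and choose any $\chi_1$ on this sheet. After replacing $Y,\chi_1$ by $\Lambda^sY(\eta/\Lambda),\chi_1(\eta/\Lambda)$, we have
\[
\cD(Y+\chi_1b\eta^{-a}\mathbf e_w)=C\Lambda^{-2a}-2\pi a\Lambda^{s-a}\re(bY_a).
\]
Fix $\Lambda$ so large that this is negative. Finally, use logarithmic cutoffs to remove the terms $O(1)$ near infinity, and to make $Y$ vanish near the center of the disk. This alters only the $k$-components, in regions where $w$ is holomorphic. It therefore adds an arbitrarily small amount to the defect.
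\end{proof}

\vspace{3mm}

We turn to a positive cluster $I$. Write $p=p_I$ and $e=e_I$, and suppose $e<\infty$. Taking $i,j$ from different children in \eqref{eqn:null} shows that $g_i=O(z^{e-p})$ for $i\in I$. In particular $k_i=O(z^e)$ if $p=1$. So in all cases the children $J$ of $I$ satisfy
\[
w_J-w_I=y_Jz^p+o(z^p),\qquad k_J-k_I=d_Jz^e+o(z^e),
\]
with distinct $y_J\in\C$ and with $d_J\in\C^2$. Fix a cutoff function $\chi$ equal to $1$ on $[0,\eps]$ and to $0$ on $[2\eps,\infty)$, where $4\eps$ is less than the distance between any two $y_J$, for every positive cluster.

Suppose that $f(\eta,w)$ is holomorphic and that, locally uniformly in $y$,
\begin{equation}\label{eqn:P}
f(\eta,w_I+z^py)=z^\lambda(P(y)+o(1)),\qquad P(y)=P_0\prod_J(y-y_J)^{n_J},
\end{equation}
where $P_0\neq0$ and $n_J\geq1$. With $n=\deg P$, we assume $\lambda\geq np$, with equality if $p=1$. For small $t>0$ put $\rho=t^{1/\lambda}$ and $\varrho=\rho^{1/N}$. We use the rescaled coordinates $(\eta/\varrho,(w-w_I)/\rho^p)$, and call them $(\eta,u)$. In these coordinates $C_t=\{f=t\}$ converges smoothly, on compact subsets of $\C^*\times\C$, to
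\[
\Sigma=\{z^\lambda P(y)=1\},\qquad z=\eta^N,\quad y=u/z^p.
\]
This curve is smooth by Euler's identity. Given a large compact domain $\Omega\subset\Sigma$, we call the corresponding domain $\Omega_t\subset C_t$ the \emph{neck} of $I$. We map it to $\C^4$ by $Z^t=(z,w,\tilde k)$, where in the original coordinates
\begin{equation}\label{eqn:neckmap}
\tilde k=k_I+\sum_J\chi\big(|w-w_J|/|z|^p\big)(k_J-k_I).
\end{equation}
After rescaling, $\tilde k=k_I+\rho^e\hat k_t$, where $\hat k_t$ converges smoothly to $\hat k=z^e\sum_J\chi(|y-y_J|)d_J$. The support of $\dbar\hat k$ in $\Sigma$ is compact, and $\cD(Z^t)=O(\rho^{2e})$. The main step is that this defect can be made negative.

\begin{lemma}\label{lem:neck}
Suppose that $e\leq\lambda$, and that $e_J>e$ for every child $J$ of $I$. Then there are $c>0$ and $\Omega$ such that, for all small $t$, the map $Z^t$ and the conformal structure can be changed away from $\del\Omega_t$ so that the defect on $\Omega_t$ is at most $-c\rho^{2e}$. If $e=\lambda$, then $c$ can be taken arbitrarily large.
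\end{lemma}

\begin{proof}
Since $e_J>e$, we have $k_i-k_I=d_Jz^e+o(z^e)$ for $i\in J$, and the $d_J$ are not all equal.

If $p>1$, then $g_i=c_0z^{e-p}+o(z^{e-p})$ with $c_0$ independent of $i\in I$, because $g_i-g_j=O(z^{e-1})$. In this case put $\kappa_J=\kappa=w_I'(0)$ and $v=\kappa z$. If $p=1$, put $c_0=\kappa=0$, $\kappa_J=y_J$ and $v=u$. In both cases $(z,v)$ is the limit of $h/\rho$ on $\Sigma$, and we set $G=c_0z^{e-p}$. Conformality, that is \eqref{eqn:null} averaged over $j\in I$ when $p>1$, gives
\begin{equation}\label{eqn:d}
e\,(d_J\one+\kappa_Jd_J\two)+pc_0y_J=0.
\end{equation}

\emph{Step 1: variations of the neck.} Let $\xi=(\xi^\eta,\xi^u)$ be a smooth compactly supported vector field on $\C^*\times\C$ which is holomorphic near the finitely many critical points of $\eta|_\Sigma$. Let $\nu_0$ be a smooth compactly supported function on $\Sigma$ which vanishes near these points. Take $\Omega$ so large that the supports of $\xi|_\Sigma$, $\nu_0$ and $\dbar\hat k$ lie in its interior. On $\Omega_t$ put
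\[
(\tilde\eta,\tilde u)=(\eta,u)+\rho^{e-p}\xi,\qquad \tilde Z=Z_I(\varrho\tilde\eta)+(0,\rho^p\tilde u,\rho^e\hat k_t).
\]
Give $\Omega_t$ the conformal structure for which $\tilde\eta$ is holomorphic. Near the critical points and near $\del\Omega_t$ this is the old structure, and $h$ remains holomorphic there. With $V=\xi^u-\xi^\eta\,du/d\eta$ and $\beta_0=(0,\dbar V)$ we find
\[
\dbar h=\rho^e(\beta_0+o(1)),\quad \dbar k=\rho^e(\dbar\hat k+o(1)),\quad \del k=\del k_I+\rho^e(\del\hat k+o(1)).
\]
The integral $\int\dbar h\cdot\del k_I$ is a constant multiple of $\int dw\wedge dk_I\two$. By Stokes' theorem it has the same value as for $\xi=0$, namely zero. So
\[
\cD(\tilde Z)=\rho^{2e}\Big(\int|\dbar\hat k|^2+|\beta_0|^2+2\re(\beta_0\cdot A)+o(1)\Big),\qquad A=\del\hat k+(G\,\del u,0).
\]

Now change the conformal structure again, by the Beltrami coefficient $\nu=\rho^{e-1}\nu_0$ in the coordinate $\tilde\eta$. This adds $(|\nu|^2\mathfrak e-2\re\nu\mathfrak h)/(1-|\nu|^2)$ to half the energy density of $X=\Pi\tilde Z$, and hence to the integrand of $\cD$. Here
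\[
\mathfrak h=\del X\cdot\overline{\dbar X}=(\del h+\overline{\dbar k})\cdot(\del k+\overline{\dbar h})
\]
is the Hopf differential. If $p>1$, conformality shows that $-h_I'\cdot k_I'$ is the mean of $(w_i'-w_I')(g_i-(k_I\two)')$, which is $o(z^{e-1})$. If $p=1$, then $k_I=0$. Therefore, with $\tau=(\del z,\del v)$,
\begin{equation}\label{eqn:hopf}
\mathfrak e=\rho^2(|\tau|^2+o(1)),\qquad \mathfrak h=\rho^{e+1}\big(\tau\cdot(A+\bar\beta_0)+o(1)\big).
\end{equation}
Setting $\beta=\beta_0-\nu_0\tau$, the final defect is $\rho^{2e}$ times
\begin{equation}\label{eqn:quad}
\int_\Sigma|\dbar\hat k|^2+|\beta|^2+2\re(\beta\cdot A)\ +o(1).
\end{equation}

\emph{Step 2: duality.} The $\beta$ obtained in Step 1 form a complex vector space. If the functional $\beta\mapsto\int\beta\cdot A$ is unbounded in the $L^2$ norm, then the integral in \eqref{eqn:quad} has infimum $-\infty$, and we are done. Otherwise the functional is represented by some $A'\in L^2$ of the same norm, and the infimum is $\int|\dbar\hat k|^2-|A'|^2$.

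The difference $A-A'$ annihilates every $\beta$. Varying $\nu_0$ gives $A-A'=\phi\,(-\del v,\del z)$ for some function $\phi$. Varying $\xi$ shows that $\phi$ is holomorphic away from the critical points of $\eta$. At a critical point, $\phi$ is meromorphic because $\phi\,dz\in L^2_{\rm loc}$, and $\phi V dz$ has zero residue for every $\xi$. Since $du\neq0$ there, $Vdz$ can be any germ of a holomorphic form. Hence $\phi$ is holomorphic on all of $\Sigma$.

The closed $\C^2$-valued form
\[
\alpha=d\hat k+(G\,du+\phi\,dv,\ -\phi\,dz)
\]
has $(1,0)$-part $A'$ and $(0,1)$-part $\dbar\hat k$, so $\alpha\in L^2$. It remains to show that $e\neq\lambda$ and that $\int|\alpha^{1,0}|^2-|\alpha^{0,1}|^2>0$.

\emph{Step 3: positivity.} Pass to a finite cover of $\Sigma$, given by a root of $z$, on which all the powers of $z$ above are single-valued. Then $y$ is a finite unbranched covering of $\C\setminus\{y_J\}$. Let $H=G$ if $p>1$ and $H=\phi$ if $p=1$, and put
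\[
R=\tfrac1ez^{1-e}\phi,\qquad W=\hat k+\tfrac1e(pGu+\phi v,\ -z\phi),\qquad\vartheta=\alpha-dW.
\]
The form $\vartheta$ is holomorphic, with
\begin{equation}\label{eqn:theta}
\vartheta\two=z^edR,\qquad \vartheta\one+\kappa\vartheta\two=H\,du-\tfrac pe\,d(Hu).
\end{equation}
Near a puncture over $y_J$ we have $\hat k=d_Jz^e$, and \eqref{eqn:d} gives
\begin{align*}
\alpha\two&=eW\two\,dz/z,& W\two&=z^e(d_J\two-R),\\
\alpha\one+\kappa_J\alpha\two&=H\,d(u-y_Jz^p),& W\one+\kappa_JW\two&=\tfrac peH(u-y_Jz^p).
\end{align*}
Being holomorphic and square integrable there, $\alpha$ extends holomorphically across the puncture. The function $z$ has a pole, and $u-y_Jz^p$ has a zero, since its size is $|z|^{p-\lambda/n_J}$. Thus $W\to0$.

Near a puncture over $y=\infty$ we have $z\to0$, and the same formulas hold with $(y_J,d_J,\kappa_J)$ replaced by $(0,0,\kappa)$. So $W\two\to0$. If $\lambda>np$, then $u$ has a pole and $W\to0$. If $\lambda=np$, then $u$ and $H$ are bounded, and so is $W$. (For $p=1$, $H=\phi$ is bounded because $z$ is a local coordinate at this puncture of $\Sigma$.)

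Hence $W$ and $\vartheta$ extend smoothly to the compactified curve, and Stokes' theorem gives
\[
\int|\alpha^{1,0}|^2-|\alpha^{0,1}|^2=\int|\vartheta|^2.
\]

Suppose $\vartheta=0$. Then $R$ is locally constant. Every component of the curve has punctures over every $y_J$, so $R\equiv d_J\two$ for all $J$. Thus $H=c_1z^{e-p}$, where $c_1=c_0$ if $p>1$ and $c_1=eR$ if $p=1$, and \eqref{eqn:d} becomes $d_J\one=-\kappa R-\frac pec_1y_J$. The $d_J$ are not all equal, so $c_1\neq0$. But then the second form in \eqref{eqn:theta} is $c_1(1-\frac pe)z^edy\neq0$, a contradiction.

Finally, suppose $e=\lambda$, so that $z^e=1/P(y)$. The limits found above say that $R/P\to0$ as $y\to\infty$, and that
\[
\frac{R-d_J\two}{P}\to0,\qquad \frac{z^{p-e}H\,(y-y_J)}{P}\to0\qquad\text{as }y\to y_J,
\]
where $z^{p-e}H$ is $c_0$ or $eR$. These limits persist when $R$ is replaced by its mean over the fibers of $y$. That mean is a polynomial of degree less than $n$ whose derivative is divisible by $P$. So it is a constant, equal to every $d_J\two$. As before we get $c_1\neq0$, and this contradicts $c_1(y-y_J)/P\to0$.
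\end{proof}

We can now prove the classification.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{(i) implies (iii).} We may assume that all multiplicities are one and that $Q\geq2$. If the root is negative, then all the tangent planes coincide, and we take them to be $\{w=0\}$. The reflection $(z,w)\mapsto(z,\bar w)$ exchanges $w_i$ and $k_i\two$, and by Lemma \ref{lem:sign} it makes the root positive. So assume that the root is positive.

Call a cluster a \emph{node} if it and all clusters containing it are positive. A \emph{leaf} is a child of a node which is not itself a node; it is a single sheet or a negative cluster. The leaves partition the sheets. Define
\[
f(z,w)=\prod_{\text{leaves }L}(w-w_L(z)),\qquad \lambda_I=\sum_{\text{leaves }L}\min\{p_I,\ord(w_L-w_I)\},
\]
where $I$ is a node or a negative leaf. Then $f$ is a reduced Weierstrass polynomial, and it satisfies \eqref{eqn:P} at each node $I$, with $\lambda=\lambda_I$. The number $\lambda_I$ increases strictly on passing to a child. Let
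\[
\mu=\min\{e_I/\lambda_I: I\text{ is a node or a negative leaf}\}.
\]
A negative leaf has $e_I=p_I<\lambda_I$. So if $\mu>1$, all leaves are single sheets, and \eqref{eqn:crit} follows by taking for $I$ the smallest cluster containing $i$ and $j$. We suppose $\mu\leq1$, and build a competitor of negative defect.

For small $t\neq0$, the set $C_t=\{f=t,\ |z|\leq r_0\}$ is a smooth bordered curve. Map it to $\C^4$ by $(z,w,\tilde k)$, where
\[
\tilde k=k_{\rm root}+\sum_{\text{nodes }I}\ \sum_{\text{children }J\text{ of }I}\chi\big(|w-w_J|/|z|^{p_I}\big)(k_J-k_I).
\]
This function is single-valued and smooth on $C_t$. Where a cutoff belonging to $I$ is not locally constant, $|f|$ is comparable to $|z|^{\lambda_I}$. So the map is holomorphic outside the necks of the nodes. The necks of non-conjugate nodes are disjoint for small $t$, and on the neck of $I$ the sum telescopes to \eqref{eqn:neckmap}. That neck therefore contributes $O(|t|^{2e_I/\lambda_I})$ to the defect, or nothing if $e_I=\infty$.

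Let $L$ be a leaf with parent $I$. Where $|z|^{\lambda_I}\geq C|t|$, Rouch\'e's theorem gives a unique root $w_L+v_t$ of $f=t$ with $|v_t|<\eps|z|^{p_I}$. It is holomorphic in $t$ and in the variable $\eta$ of $L$, we have $\tilde k=k_L$ along it, and
\begin{equation}\label{eqn:v}
v_t=\frac t{f_w(z,w_L)}\big(1+O(|t||z|^{-\lambda_I})\big).
\end{equation}
We correct the boundary as follows.

If $L$ is a single sheet, we cut off $v_t$ on $r_0/2\leq|z|\leq r_0$. This contributes $\re(c_Lt)+O(|t|^2)$ to the defect, for some constant $c_L$.

If $L$ is negative, let $\varrho=|t|^{1/(N\lambda_L)}$, with $N$ and $s$ now those of $L$. As $t\to0$ along a ray, \eqref{eqn:v} gives $\varrho^{-s}v_t(\varrho\eta)\to b\eta^{-a}$ locally uniformly on $\C^*$, where $b\neq0$ and $a=N(\lambda_L-p_L)$ is a positive integer. Take the original sheets of $L$, graft the model of Lemma \ref{lem:pole} at scale $\varrho$, and add $\chi_1(\eta/\varrho)v_t\mathbf e_w$ on the distinguished disk. For a small fixed $\delta$, this disk now agrees with $C_t$ along the circle $|\eta|=\delta\varrho$. Delete the inside of that circle from the disk, and delete the annulus $\{w=w_L+v_t,\ |\eta|>\delta\varrho\}$ from $C_t$. As in \eqref{eqn:graft}, the new piece has defect
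\[
-c\varrho^{2s}+o(\varrho^{2s})-2\pi\re\frac1{2\pi i}\oint v_t\,dk_L\two,
\]
where $c>0$ and $\varrho^{2s}=|t|^{2e_L/\lambda_L}$. Moving the contour to $|z|=r_0$ shows that the last term is again $\re(c_Lt)+O(|t|^2)$, with $c_L$ independent of the ray and of the model.

We now have a competitor. Choose the ray so that $\sum_L\re(c_Lt)\leq0$; after multiplying $f$ by a unit constant, it is $t>0$. If $I$ is a node with $e_I=\mu\lambda_I$, then each child $J$ is a single sheet or has $e_J\geq\mu\lambda_J>e_I$. So we can apply Lemma \ref{lem:neck} on the neck of every such node. The total defect is then at most
\[
-ct^{2\mu}+o(t^{2\mu})+Ct^2.
\]
Here $c>0$, the constant $C$ does not depend on the changes made in the necks, and $c$ is as large as we like if $\mu=1$. For small $t$ this contradicts \eqref{eqn:D}.

\vspace{3mm}

\emph{(iii) implies (ii).} By \eqref{eqn:crit} the $w_i$ are distinct, and every cluster with at least two sheets is a node with $e_I\geq\lambda_I+\sigma$, for some $\sigma\in(0,1)$. Let $f=\prod(w-w_i)$. Let $K$ and $\phi$ be the polynomials in $w$ of degree less than $Q$ with $K(z,w_i)=k_i$ and $\phi(z,w_i)=g_i$. We claim that
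\begin{equation}\label{eqn:interp}
|K_w(z,w_i)|+|z\phi_w(z,w_i)|+|g_i|\leq C|z|^\sigma|f_w(z,w_i)|.
\end{equation}
This is clear if $Q=1$. Otherwise, let $J$ be a child of $I$, and let $\Psi$ be the polynomial of degree less than $Q$ which is $1$ at $w_j$ for $j\in J$, and $0$ at the other $w_j$. The residues of $\Psi/((w-w_i)f)$ sum to zero, so
\[
\frac{\Psi_w(z,w_i)}{f_w(z,w_i)}=-\frac1{2\pi i}\oint_{|w-w_J|=\eps|z|^{p_I}}\frac{dw}{(w-w_i)f}=O(|z|^{-\lambda_I}).
\]
Now $K-k_{\rm root}$ is the sum of these polynomials with coefficients $k_J-k_I=O(z^{\lambda_I+\sigma})$. The same holds for $\phi$, with the derivatives of the second components as coefficients. This bounds the first two terms in \eqref{eqn:interp}.

For the third, choose $j\neq i$ with $\ord(w_i-w_j)$ maximal. The right side of \eqref{eqn:crit} is then $\ord(w_i-w_j)+\ord f_w(z,w_i)$, and the bound follows from \eqref{eqn:null}.

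Lagrange's formula and \eqref{eqn:interp} give $K_w=O(|z|^\sigma)$ and $\phi_w=O(|z|^{\sigma-1})$ for bounded $w$. As $K$ and $\phi$ are single-valued, they extend holomorphically across $z=0$. On $C=\{f=0\}$ we have $K_z=g_i(-w_i',1)-K_ww_i'$, so \eqref{eqn:interp} gives \eqref{eqn:K}.

\vspace{3mm}

\emph{(ii) implies (iii).} After a unitary change of coordinates, we may take $f=\prod_{i=1}^Q(w-w_i)$ with $w_i=O(z)$. Then $|Df|$ is comparable to $|f_w|$ on $C$. Since $DK(0)=0$, we have $k_i=K(z,w_i)=o(z)$, and we may assume $Q\geq2$.

Write $K=K^\flat+fU$ with $K^\flat$ of degree less than $Q$ in $w$, and let $c_l=(K^\flat_w/f_w)(z,w_l)$. By \eqref{eqn:K} each $c_l$ tends to $-U(0)$, while $\sum c_l=0$ because $K^\flat_w$ has degree at most $Q-2$. So $c_l=o(1)$. Integrating $K^\flat_w=\sum_lc_l\prod_{m\neq l}(w-w_m)$ along the segment from $w_i$ to $w_j$ gives
\[
|k_i-k_j|=o(1)\prod_l\max\{|w_i-w_j|,|w_i-w_l|\},
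\]
which is \eqref{eqn:crit}.

\vspace{3mm}

\emph{(iii) implies (i).} Take $K$ and $\phi$ as in \eqref{eqn:interp}, and put $u_i=w-w_i$. The $\C^2$-valued holomorphic form
\[
a=(dK\one+\phi\,dw,\ dK\two-\phi\,dz)
\]
vanishes on $TC$, and its coefficients have degree less than $Q$ in $w$. Partial fractions and \eqref{eqn:interp} give
\begin{equation}\label{eqn:a}
a=f\sum_ic_i\frac{du_i}{u_i},\qquad c_i=O(|z|^\sigma).
\end{equation}

For small $\delta,\delta_0>0$, let $\psi=\delta_0|f|^2(1+\sum_i|u_i|^{2\delta})$. Off $C\cup\{z=0\}$, its Levi form on a vector $v\in\C^2$ is
\[
L(v)=\delta_0|f|^2\Big(\Big|\sum_lb_l\Big|^2+\sum_i|u_i|^{2\delta}\Big|\delta b_i+\sum_lb_l\Big|^2\Big),\qquad b_i=\frac{du_i(v)}{u_i}.
\]
This extends continuously to a neighborhood of $0$, and vanishes on $TC$. The form $\frac i2\del\dbar\psi$ is therefore continuous. It is closed as a distribution, since the exceptional set has codimension two.

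Fix $n$ larger than every $\ord(w_i-w_j)$ with $i\neq j$. Near $0$, at most one of the $|u_i|$ is less than $|z|^n$. Hence $L(v)\geq c|z|^{2n\delta}|f|^2\sum|b_i|^2$. Taking $n\delta<\sigma$ and $\delta_0$ small, we obtain from \eqref{eqn:a} that
\begin{equation}\label{eqn:levi}
4|a(v)|^2\leq L(v)\leq|v|^2\quad\text{near }0.
\end{equation}

Consider the closed continuous $2$-form
\[
\omega=(\mathrm{id},K)^*\Theta+\re(2i\phi\,dz\wedge dw)-\tfrac i2\del\dbar\psi.
\]
Let $h$ be any smooth map from a Riemann surface to a small ball in $\C^2$, and let $Z=(h,K\circ h)$. Then $\del k=a(\del h)+\phi\,(-\del w,\del z)$. By \eqref{eqn:energy} and \eqref{eqn:levi}, the energy density $\mathfrak e$ of $\Phi\circ h$ satisfies
\[
\mathfrak e-h^*\omega=2|\dbar Z|^2+4\re(\dbar h\cdot a(\del h))+L(\del h)-L(\dbar h)\geq0,
\]
with equality if $h$ is a holomorphic map into $C$. The map $\Phi$ is a local diffeomorphism, so any oriented $2$-plane is the image of the differential of some $\Phi\circ h$ at a point where that differential is conformal. Thus $(\Phi^{-1})^*\omega$ has comass at most one, and it restricts to the area form on $T$. So $T$ is calibrated in a small ball, and is area-minimizing there.
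\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pic}]
Suppose that $x$ is singular. By Theorem \ref{thm:chang} we may assume that $T$ consists of two unbranched disks, or of one disk with $Q\geq2$. Use normal coordinates at $x$, write the metric as the Euclidean one plus $\gamma$, and write $E_M$ for the energy of maps into $M$. We shall find a surface with the same boundary and smaller energy.

Let $(z,w)$ be complex linear coordinates for an orthogonal complex structure on $T_xM$. The plane spanned by $\del_z,\del_w$ is isotropic, so
\[
\cK=R(\del_z,\del_w,\del_{\bar z},\del_{\bar w})>0.
\]
For a holomorphic map $(z,w)$, put $\xi=z\del_z+w\del_w$. The quadratic Taylor term of $\gamma$ contributes $B=-\frac23R(\xi+\bar\xi,\del\xi,\xi+\bar\xi,\overline{\del\xi})$ to the energy density. Average $B$ over the torus which rotates $z$ and $w$ separately. Using the Bianchi identity
\[
R(\del_{\bar z},\del_z,\del_w,\del_{\bar w})=R(\del_{\bar z},\del_w,\del_z,\del_{\bar w})-\cK,
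\]
the average is
\begin{equation}\label{eqn:B}
-\cK|z\,dw-w\,dz|^2+c_1|d(zw)|^2+c_2|z\,dz|^2+c_3|w\,dw|^2
\end{equation}
for real constants $c_j$. Here $|\theta|^2$ stands for $\frac i2\theta\wedge\bar\theta$, so the last three terms are closed forms. We distinguish two cases.

\vspace{3mm}

\emph{Case (1): two disks $X_1,X_2$ with different tangent planes.} Both planes are complex lines. So we can choose $(z,w)$ such that $\Phi(z,w)=X_1(z)+X_2(w)$ has $D\Phi(0)=\mathrm{id}$. There is a smooth $(1,1)$-form $\omega$ with $E_M(\Phi\circ h)=\int h^*\omega$ for all holomorphic $h$.

The Euclidean part of $\omega$ consists of a form in $z$ alone, a form in $w$ alone, and a mixed term with coefficient proportional to $\langle\del_zX_1,\del_{\bar w}X_2\rangle$. As $\Delta X_\alpha(0)=0$, the torus average of the mixed term is $O(|zw|^3)$. By \eqref{eqn:B} and torus invariance, the average of $\omega$ is a closed form plus
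\[
-\cK|z\,dw-w\,dz|^2+O(|z|^2+|w|^2)\big(|z\,dw|^2+|w\,dz|^2\big).
\]
Take the annulus $\{zw=t\}$, cut it off radially to the axes near $|z|=r_0$ and $|w|=r_0$, and apply $\Phi$. On the cutoff regions, the energy differs from the integral of $\omega$ by $\re(ct)+O(|t|^2)$. Elsewhere $z\,dw=-w\,dz=-t\,dz/z$. So the mean over $\arg t$ of the change in energy is
\[
-8\pi\cK|t|^2\log(1/|t|)+O(|t|^2),
\]
which is negative for small $t$.

\vspace{3mm}

\emph{Case (2): there is a single tangent plane $\{w=0\}$.} Let $X$ parametrize the disk or disks, and let $\Pi Z$ be the sum of the harmonic monomials in a Taylor polynomial of $X$ of high degree. After a holomorphic change of parameter, the first component of $Z$ is $z=\zeta^{Q_\alpha}$. We obtain sheets $X_i(z)$ and $Z_i(z)$.

The order $p_{ij}$ of $X_i-X_j$ is bounded independently of the chosen degree. For one disk this follows from the separation in Theorem \ref{thm:chang}, and for two embedded disks from unique continuation. The Christoffel symbols vanish at $0$, so the harmonic map equation gives $\Delta(X_i-X_j)=O(|z|^{p_{ij}})$. The non-harmonic monomials of $X_i-X_j$ thus have order at least $p_{ij}+2$, and $\ord(Z_i-Z_j)=p_{ij}>1$.

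Fix a cluster $I$ whose children are single sheets. Put $p=p_I$, $e=e_I$, $q=\#I$ and $\lambda=qp$, so that $\lambda>p+1$. Every sheet belongs to a conjugate of $I$. With $X_I$ the mean of the $X_i$ over $I$, and $U_i=Z_i-Z_I$, we have
\[
X_i=X_I+\Pi U_i+S_i,\qquad S_i=O(|z|^{p+2}),\qquad X_I=\Pi Z_I+O(|z|^3),
\]
and these estimates may be differentiated.

Consider a map $X_I+\Pi U+S$ with $U=O(|z|^p)$ and $S=O(|z|^{p+2})$, and with the corresponding bounds on first derivatives. Its Hopf differential in $M$ differs from the Euclidean one of $\Pi(Z_I+U)$ by a term independent of $U$ and $S$, plus $O(|z|^{p+1})dz^2$. The $X_i$ are conformal, so it follows that \eqref{eqn:null} holds up to $O(|z|^{p+1})$. When $e<p+1$, it also follows that \eqref{eqn:d} holds, and that \eqref{eqn:hopf} holds in $M$ for the map $X_I+\Pi(\tilde Z-Z_I)$.

\emph{A comparison formula.} Let $\tilde Z=Z_I+\tilde U$ be defined on a $q$-sheeted branched covering of the $\eta$-disk, and assume the following.
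\begin{itemize}
\item Over $|z|\leq\Lambda\rho$, we have $\sup|\tilde U|^2+\int|\nabla\tilde U|^2=O(\rho^{2p})$.
\item Over $\Lambda\rho\leq|z|\leq r_0$, we have $\tilde U=U_i+V_i$. The $V_i$ sum to zero, are holomorphic for $|z|\leq r_0/2$, and vanish near $|z|=r_0$. They satisfy $|V_i|+|z||\nabla V_i|\leq C\rho^\lambda|z|^{p-\lambda}$, with $C$ independent of $\Lambda$.
\end{itemize}
Let $\tilde X=X_I+\Pi\tilde U+\tilde S$, where $\tilde S$ is $S_i$ cut off radially so as to vanish for $|z|\leq\Lambda\rho$ and equal $S_i$ for $|z|\geq2\Lambda\rho$.

For a map $X_I+\Xi$, let $F(\Xi)$ be the contribution of $\gamma$ to the energy density, minus its terms of order zero and one in $(\Xi,\nabla\Xi)$. We claim that, as $\rho\to0$,
\begin{align}
E_M(\tilde X)-E_M(X)={}&2\cD(\tilde Z|_{|z|\leq\Lambda\rho})+\int_{|z|\leq\Lambda\rho}\big(F(\Pi\tilde U)-F(\Pi U)\big)\label{eqn:compare}\\
&+\ell(V)+\big(O(\Lambda^{2(p+1-\lambda)})+o(1)\big)\rho^{2p+2}.\nonumber
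\end{align}
Here the integral is summed over sheets and is $O(\rho^{2p+2})$, and $\ell$ is a real linear functional depending only on $\rho$ and $\Lambda$.

To see this, expand both energies as
\[
E_M(X_I+\Xi)=qE_M(X_I)+dE_M(X_I)\big[\textstyle\sum\Xi\big]+E(\Xi)+\displaystyle\int F(\Xi).
\]
Averaging the harmonic map equation over $I$ shows that $X_I$ has tension $O(|z|^{2p-1})$. The sum $\sum\Xi$ over sheets vanishes for $X$. For $\tilde X$ it is $O(\rho^p)$ and is supported in $|z|\leq\Lambda\rho$. So the second term is $O(\rho^{3p+1})=o(\rho^{2p+2})$.

Since $\Pi U$ is harmonic, \eqref{eqn:energy} shows that the third term changes by $2\cD(\tilde U)$, plus a term linear in $V$, plus $O(\rho^{2p+4})$. As in \eqref{eqn:graft} we have $\cD(\tilde U)=\cD(\tilde Z)$. The part of this over $|z|\geq\Lambda\rho$ is linear in $V$ up to $O(\rho^{2\lambda})$.

In the fourth term, cutting off $S_i$ costs $O(\rho^{2p+4})$. Adding $V$ contributes a linear term and an error bounded by
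\[
C\int_{|z|\geq\Lambda\rho}|V|^2+|z|^2|\nabla V|^2\leq C\Lambda^{2(p+1-\lambda)}\rho^{2p+2}.
\]
This proves \eqref{eqn:compare}. Note that changing $\Lambda$ changes $\ell(V)$ by $O(\rho^{2p+2})$.

Taking $V=0$ in \eqref{eqn:compare} shows that every model has $\cD(Y)\geq0$, so Lemma \ref{lem:sign} holds for $I$. After reflecting $w$ if necessary, we may assume that $I$ is positive.

Let $f=\prod_{i\in I}(w-w_i)$, regarded as a function of $(\eta,w)$. For $t\in\C^*$ put $\rho=|t|^{1/\lambda}$. If $\Lambda$ is large, the curve $C_t=\{f=t\}$ has sheets $w_i+v_{i,t}$ over $|z|\geq\Lambda\rho$, as in \eqref{eqn:v}, and $\sum_iv_{i,t}=0$. In both constructions below, $V_i$ is $v_{i,t}$ times a fixed vector function of $z$, which includes a cutoff on $r_0/2\leq|z|\leq r_0$. So $V$ is holomorphic in $t$ and vanishes at $t=0$, and $\ell(V)$ has mean zero over $\arg t$.

\emph{Suppose $e<p+1$.} Map $C_t$ to $\C^4$ by \eqref{eqn:neckmap}, and cut off the $v_{i,t}$. Choose a sequence $t\to0$ with $\ell(V)\leq0$ and with $\arg t$ convergent. The proof of Lemma \ref{lem:neck} applies along this sequence, as it uses only the convergence of the rescaled curves. Enlarge $\Lambda$ so that the neck lies over $|z|\leq\Lambda\rho$. Apply the vector field $\xi$, use \eqref{eqn:compare}, and then change the conformal structure by $\nu$, using \eqref{eqn:hopf} in $M$. The total change in energy is at most $-2c\rho^{2e}+O(\rho^{2p+2})$, which is negative.

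\emph{Suppose $e\geq p+1$.} There is $d\in\C^2$ such that
\[
k_i-k_I=z(w_i-w_I)\,d+o(z^{p+1})\quad\text{for all }i\in I.
\]
On $C_t$ put $\tilde U=(w-w_I)(0,1,zd)$. Add the remainders $o(z^{p+1})$, cut off on $\Lambda\rho/2\leq|z|\leq\Lambda\rho$, and cut off the $v_{i,t}$ near $|z|=r_0$. As $h$ is holomorphic over $|z|\leq\Lambda\rho$, the defect in \eqref{eqn:compare} is $o(\rho^{2p+2})$.

For $\arg t=\theta$, the rescaled curves converge, uniformly in $\theta$, to $\Sigma_\theta=\{z^\lambda P(u/z^p)=e^{i\theta}\}$, where we now include the points with $\eta=0$. The original sheets converge to $\Sigma_*=\bigcup_i\{u=y_iz^p\}$. So $\rho^{-2p-2}$ times the integral in \eqref{eqn:compare} tends to
\begin{equation}\label{eqn:limit}
\int_{\Sigma_\theta\cap\{|z|\leq\Lambda\}}B_2-\int_{\Sigma_*\cap\{|z|\leq\Lambda\}}B_2,
\end{equation}
where $B_2$ is the part of $B$, evaluated on $(z,u)$, which is quadratic in $(u,\del u)$.

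The rotations $(z,u)\mapsto(e^{i\alpha}z,e^{ip\alpha}u)$ permute the $\Sigma_\theta$ and preserve $\Sigma_*$. Since $p>1$, averaging $B_2$ over these rotations is the same as averaging it over the torus. So in the mean of \eqref{eqn:limit} over $\theta$, we may replace $B_2$ by $-\cK|z\,du-u\,dz|^2+c_1|d(zu)|^2$. Write
\[
z\,du-u\,dz=\tfrac{p-1}{p+1}\,d(zu)+\tfrac2{p+1}\,\vartheta,\qquad\vartheta=z\,du-pu\,dz.
\]
The form $\vartheta$ vanishes on $\Sigma_*$ but not on $\Sigma_\theta$. By Stokes' theorem, every term containing $d(zu)$ becomes a bilinear integral over $|z|=\Lambda$. There, the values of $zu$ and of $z\vartheta/dz$ on $\Sigma_\theta$ and on $\Sigma_*$ differ by terms of size $O(\Lambda^{p+1-\lambda})$ with mean zero in $\theta$. Hence the mean of \eqref{eqn:limit} is
\[
-\frac{4\cK}{(p+1)^2}\int_{\Sigma_0\cap\{|z|\leq\Lambda\}}|\vartheta|^2+O(\Lambda^{2(p+1-\lambda)}).
\]
Taking first $\Lambda$ large and then $\rho$ small, the mean of \eqref{eqn:compare} over $\arg t$ is negative. This contradicts minimality and completes Case (2).
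\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The map $\Phi$ of Theorem \ref{thm:main} is real-analytic with $D\Phi(0)=\mathrm{id}$, and a reduced plane curve germ is carried to an algebraic one by a biholomorphism \cite{samuel}.

Conversely, let $C$ be a singular germ, with no branch tangent to $\{z=0\}$. On each branch define $k$ by $k(0)=0$ and $dk=z^n(-dw,dz)$. For large $n$ the disks $h+\bar k$ satisfy \eqref{eqn:crit}. So their sum $T$ is minimizing near $0$, and $\spt T=\Phi(C)$. If $T$ were holomorphic for an orthogonal complex structure, then $Z=(h,k)$ would take values in a complex $2$-plane. As $h$ spans $\C^2$, this would make $k$ a linear function of $h$, which is impossible for large $n$ because $k\two=z^{n+1}/(n+1)$.
\end{proof}

\end{document}
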